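\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{\bf Piecewise smooth non-analytic interfaces\\ always scatter, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a bounded penetrable scatterer in $\R^n$, $n\ge2$, whose refractive index is real-analytic near a boundary point and jumps there. If the interface is piecewise $C^\infty$ but not analytic at this point, we prove that every incident wave is scattered. Nothing is assumed about the zeros of the wave. The main step is a free boundary theorem without a non-degeneracy condition: a $C^\infty$ hypersurface is analytic if, on one side of it, an equation $\Delta w+bw=f$ with analytic $b$ and $f\not\equiv0$ has a solution with vanishing Cauchy data. Local uniqueness for shape identification from one far-field pattern follows.

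\vspace{.15in}\noindent{\bf Keywords}: non-scattering energy, weakly singular points, free boundary, analyticity, inverse medium scattering.
\end{abstract}

\section{Introduction}
Let $D\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain with connected exterior $D^e=\R^n\setminus\overline D$. Let $q\in L^\infty(\R^n)$ be a real refractive index with $q=1$ in $D^e$, and let $k>0$. An incident wave is a solution $u^{in}\not\equiv0$ of $\Delta u^{in}+k^2u^{in}=0$ in a connected neighborhood of $\overline D$. It generates a scattered field $u^{sc}\in H^2_{loc}(\R^n)$ satisfying
\begin{equation}\label{scat}
\Delta u^{sc}+k^2q\,u^{sc}=k^2(1-q)u^{in}\quad\mbox{in }\R^n,\qquad
\lim_{r\to\infty}r^{\frac{n-1}2}(\partial_ru^{sc}-iku^{sc})=0 .
\end{equation}
The far-field pattern $u^\infty$ is the coefficient of $e^{ikr}r^{(1-n)/2}$ in the expansion of $u^{sc}$ at infinity. By Rellich's lemma, $u^\infty\equiv0$ if and only if $u^{sc}=0$ in $D^e$; see \cite{CK}. We study two questions.
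\begin{description}
\item[(i)] Which local features of $\partial D$ force $u^\infty\not\equiv0$ for every $k$ and every $u^{in}$?
\item[(ii)] Are these features detected by a single far-field pattern?
\end{description}

The first answer to (i) was given for rectangular corners in \cite{BPS}. Other corners, edges and circular cones were treated in \cite{PSV,EH}. For milder singularities, the following are known to scatter every incident wave:
\begin{itemize}
\item planar interfaces made of two different monomial arcs, for a constant index (Li, Hu and Yang \cite{LHY1});
\item planar piecewise analytic interfaces with a jump in some derivative, for an analytic index (the same authors \cite{LHY2});
\item non-$C^1$ points of planar convex or piecewise $C^1$ domains, and edges with a jump of the normal in $\R^n$ (Salo and Shahgholian \cite{SS2}).
\end{itemize}
It was conjectured in \cite{LHY1} that non-analyticity at one point is enough, and the case of a $C^\infty$ interface was left open in \cite{LHY2}. Cakoni and Vogelius \cite{CV} and Salo and Shahgholian \cite{SS1} proved that a non-analytic point $O$ of a Lipschitz interface scatters those waves for which $(q(O)-1)u^{in}(O)\ne0$; see also the survey \cite{CV2}. This condition is needed to apply free boundary theory, in particular the hodograph method of Kinderlehrer and Nirenberg \cite{KN}. Regularity of the free boundary at zeros of the right-hand side is listed as an open problem in \cite{SS2}, both in the plane and for $n\ge3$.

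We remove the non-vanishing condition for all piecewise $C^\infty$ interfaces, in every dimension. The main difficulty lies in dimensions $n\ge3$, where the zeros of $u^{in}$ on $\partial D$ may form a complicated set and conformal maps are not available.

\section{Main results}
Put $d=n-1$. From now on points of $\R^n$ are written $(x,x_n)$ with $x\in\R^d$.

\begin{definition}\label{def:ps}
The interface is piecewise smooth near $O\in\partial D$ if, after a rigid motion, $D=\{x_n>\phi(x)\}$ near $O$, where $\phi$ is continuous and has the following property. In suitable $C^\infty$ local coordinates of $\R^d$ there are finitely many hyperplanes such that, on each component of their complement, $\phi$ is the restriction of a function in $C^\infty(\R^d)$.
\end{definition}

This class contains all $C^\infty$ interfaces, curvilinear edges and vertices, and the strongly and weakly singular points of \cite{LHY1,LHY2}.

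\begin{theorem}\label{TH}
Suppose that $\partial D$ is piecewise smooth near $O$ but is not analytic in any neighborhood of $O$. Suppose that $q|_D$ extends to a real-analytic function $q_0$ near $O$ with $q_0(O)\ne1$. Then $D$ scatters every incident wave at every wavenumber. If $\partial D$ is $C^\infty$ near $O$, the condition $q_0(O)\neq1$ can be replaced by $q_0\not\equiv1$.
\end{theorem}

The main ingredient is the following local statement. For $f(0)\ne0$ it is contained in \cite{KN}.

\begin{theorem}\label{FB}
Let $b$ and $f\not\equiv0$ be real-valued and real-analytic near $0\in\R^n$, and put $L=\Delta+b$. Let $\phi$ be $C^\infty$ near $0\in\R^d$, with $\phi(0)=0$. Suppose that near $0$ there is a function $w\in H^2$ with
\[
Lw=f\quad\mbox{in }\{x_n>\phi(x)\},\qquad w=\partial_\nu w=0\quad\mbox{on }\Gamma=\{x_n=\phi(x)\}.
\]
Then $\phi$ is real-analytic near $0$.
\end{theorem}

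To deduce Theorem \ref{TH}, assume $u^\infty\equiv0$. Taking the real or the imaginary part of \eqref{scat}, we obtain near $O$
\begin{equation}\label{loc}
Lw=f\chi_D,\qquad w=0\ \mbox{ outside }D,\qquad f=k^2(1-q_0)u,
\end{equation}
where $b=k^2q_0$ and $u\not\equiv0$ is a real solution of $\Delta u+k^2u=0$. In Section \ref{sec:edge} we show that $\phi\in C^\infty$ if $q_0(O)\ne1$. Theorem \ref{FB}, which is proved in Section \ref{sec:smooth}, then shows that $\phi$ is analytic, a contradiction.

\begin{corollary}
Let $(D_j,q_j)$, $j=1,2$, be two scatterers, and let $U$ be the unbounded component of $\R^n\setminus\overline{D_1\cup D_2}$. Suppose that $(D_2,q_2)$ satisfies the hypotheses of Theorem \ref{TH} at a point $O\in\partial U\setminus\overline{D_1}$. Then the two far-field patterns differ for every entire incident wave.
\end{corollary}
\begin{proof}
Otherwise the total fields $u_1,u_2$ agree in $U$. The field $u_1$ does not vanish identically near $O$, for then $u^{in}$ would be entire and radiating, hence zero. So \eqref{loc} holds with $w$ and $u$ the real or the imaginary parts of $u_2-u_1$ and $u_1$. The argument above gives a contradiction.
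\end{proof}

\section{Singular edges always scatter}\label{sec:edge}

\begin{lemma}\label{lem:edge}
Assume \eqref{loc} in an open set where $q_0\ne1$. Let $\sigma$ and $\phi_\pm$ be smooth, $\nabla\sigma\neq0$, and suppose that $\phi=\phi_\pm$ for $\pm\sigma\ge0$. Then $\delta=\phi_--\phi_+$ vanishes to infinite order on $\Sigma=\{\sigma=0\}$.
\end{lemma}

Apply this lemma at the points lying on exactly one of the hyperplanes of Definition \ref{def:ps}. By continuity, adjacent pieces of $\phi$ have the same Taylor series on their closed common wall. Any two pieces meeting at a point are linked by a chain of walls through that point. Hence $\phi\in C^\infty$.

\begin{proof}
We use the following blow-up principle, in which $B_r$ is the ball of radius $r$ about $0$. Let $v\in L^2$ and $Lv=S$ near $0$. Suppose that $r^{-p}S(r\,\cdot)$ is bounded in some $H^{-j}(B_1)$ and tends weakly to $S_0\ne0$ as $r\to0$. Then suitable multiples of $v(r\,\cdot)$ converge along a sequence to a distribution $v_0$ with
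\begin{equation}\label{blow}
v_0\ne0,\qquad\Delta v_0=\theta S_0\ \mbox{ in }B_1,\qquad 0\le\theta\le1 .
\end{equation}
Indeed, put $\lambda(r)=r^{p+2}+\|v(r\,\cdot)\|_{H^{-j}(B_1)}$. Since $\lambda(r)\ge r^{p+2}$, we have $\lambda(r)\le C\lambda(r/2)$ along a sequence $r\to0$. By elliptic regularity, $v(r\,\cdot)/\lambda(r)$ is bounded in $H^{2-j}_{loc}(B_1)$. A subsequence therefore converges in $H^{-j}_{loc}(B_1)$ to a solution $v_0$ of the equation, with $\theta=\lim r^{p+2}/\lambda(r)$. The doubling inequality shows that $v_0$ and $\theta$ are not both zero, so $v_0\ne0$.

Suppose that the lemma is false. In a smaller open set meeting $\Sigma$, $\delta$ is $\sigma^\beta$ times a function without zeros, for some $\beta\ge1$.

{\bf Case 1: $\beta=1$.} This case is known \cite{EH,SS2}, and we include a short proof. Put the origin at a point of the edge where $u$ has the least order of vanishing, say $p$. The leading Taylor term $P$ of $f$ is harmonic and depends only on the two variables normal to the edge. Apply \eqref{blow} with $v=w$ and $S_0=P\chi_K$, where $K$ is the tangent wedge. Its opening $\omega$ satisfies $\sin\omega\ne0$.

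The function $v_0$ is $C^1$ and vanishes outside $K$. By Holmgren's theorem it agrees in $K$ with the homogeneous polynomial $Q$ in two variables which solves $\Delta Q=\theta P$ with zero Cauchy data on one face. Thus $Q\ne0$ is biharmonic and has zero Cauchy data on two different lines. Its degree $l+1$ is therefore at least $4$. In polar coordinates, its angular part is a combination of
\[
\sin l\vartheta\,\sin\vartheta\qquad\mbox{and}\qquad l\cos l\vartheta\,\sin\vartheta-\sin l\vartheta\,\cos\vartheta .
\]
Up to sign, their Wronskian at $\omega$ is $l^2\sin^2\omega-\sin^2l\omega>0$. This is a contradiction.

{\bf Case 2: $\beta\ge2$.} Put $t=x_n-\phi_+(x)$, and let $\ord$ denote the least order of vanishing along $\Sigma$. Expand $u\sim\sum u_j(x)t^j$ and set
\[
o=\min(\ord u_0,\ord u_1+1),\qquad \nu=\min(\ord u_0,\ord u_1+\beta)\le o+\beta-1 .
\]
The Helmholtz equation gives $\ord u_j\ge o-j$ by induction. Hence $o<\infty$, and $\ord u_j+j\beta>\nu$ for $j\ge2$. For $t$ between $0$ and $\delta$ we thus have
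\[
f=\sigma^\nu\big(c_0(x)+c_1(x)\,t/\delta+O(\sigma)\big),\qquad (c_0,c_1)\not\equiv0\mbox{ on }\Sigma .
\]
The smooth functions $m_j(x)=\int_0^\delta t^jf\,dt$ satisfy
\[
m_0=\sigma^\nu\delta\,\big(c_0+\tfrac12c_1+O(\sigma)\big),\qquad m_1=\sigma^\nu\delta^2\big(\tfrac12c_0+\tfrac13c_1+O(\sigma)\big).
\]
Therefore $p:=\min(\ord m_0-1,\ord m_1-2)\le\nu+2\beta-2$. Put the origin at a point of the edge where this minimum is attained.

By Borel's lemma there is a smooth $w_+$ with zero Cauchy data on $\{t=0\}$ such that $Lw_+-f=O(t^\infty)$. Then $v=w-w_+\chi_{\{t>0\}}$ satisfies $Lv=S=f(\chi_D-\chi_{\{t>0\}})+O(t^\infty)$. For a test function $\varphi$, Taylor's formula gives
\[
\langle S(r\,\cdot),\varphi\rangle=-\int_{\sigma(rx)<0}\Big(\frac{m_0(rx)}r\,\varphi+\frac{m_1(rx)}{r^2}\,\partial_n\varphi\Big)dx+O\big(r^{\nu+3\beta-3}\|\varphi\|_{C^2}\big),
\]
where $\varphi$ and $\partial_n\varphi$ are evaluated at $(x,\phi_+(rx)/r)$. Since $\nu+3\beta-3>p$, we obtain \eqref{blow}, with $S_0$ the sum of a single and a double layer on one half of the tangent hyperplane.

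Now $v_0$ is harmonic off this half-hyperplane and vanishes below the hyperplane. By analytic continuation it is supported in the hyperplane. But the Laplacian of a nonzero distribution supported in a hyperplane has transversal order at least two. This contradicts \eqref{blow}.
\end{proof}

\section{Smooth non-analytic points always scatter}\label{sec:smooth}
This section proves Theorem \ref{FB}. We may assume that $w$ is real and $\nabla\phi(0)=0$. By elliptic regularity $w$ is smooth up to $\Gamma$, and we extend it smoothly across $\Gamma$. Put $g_0(x)=f(x,\phi(x))$. We distinguish two cases:
\begin{center}
Case 1: $g_0$ vanishes to infinite order at $0$;\qquad Case 2: $g_0$ has finite order at $0$.
\end{center}

Below, $c$ and $C$ are positive constants which may change from line to line, and $h$ is a small length. For a fixed integer $m\ge0$ we write $J_lP=(l^{|\alpha|}\partial^\alpha P)_{|\alpha|\le m}$. We use three elementary facts.

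\begin{description}
\item[(F1)] Suppose that on a ball, half-ball or cylinder of size $h$, the derivatives of $F$ of each order $K$ are bounded by $h^{-C_K}$. If $\|F\|_{L^2}\le\eta\le1$, then $|\partial^\alpha F|\le h^{-C}\eta^{1-\eps}$ for each fixed $\alpha$ and $\eps>0$. This is the usual interpolation inequality.

\item[(F2)] Let $P$ be a polynomial of degree at most $m$ on $\C^d$. For every $z$ and $l>0$ there is $Z\in\C^d$ with $|Z|\le l$ and $|P(z+e^{i\theta}Z)|\ge c|J_lP(z)|$ for all $\theta$. To see this, restrict $P$ to the complex line joining $z$ to a maximum point of $|P|$ on the ball $\overline{B(z,l)}$, and choose a circle away from the zeros.

\item[(F3)] Let $g$ be bounded in $C^{m+1}$, with $|\partial_1^mg|\ge c$. If $g$ and $F$ are holomorphic, then $|F(z)|\le Ch^{-m}\sup_{B(z,h)}|gF|$. This follows from (F2) for the Taylor polynomial of $g$ and the maximum principle.

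If instead $F$ obeys the derivative bounds of (F1) on a real ball of radius $h$, and $|gF|\le\eta\le1$ there, then $|F|\le h^{-C}\eta^{1-\eps}$ at the center. Indeed, the segment of length $l=h\eta^{\eps/(m+1)}$ in the $x_1$-direction contains $K$ points, at mutual distances at least $cl$, at which $|g|\ge cl^m$. Lagrange interpolation gives $|F|\le C\eta l^{-m}+l^Kh^{-C}$, and we take $K$ large.
\end{description}

\subsection{Proof of Theorem \ref{FB} in Case 1}
The Taylor series $\hat\phi$ of $\phi$ satisfies $f(x,\hat\phi)=0$. This equation has only finitely many formal solutions without constant term, since each gives a prime factor of $f$ in $\R[[x,x_n]]$. By Artin's theorem \cite{Ar}, it has convergent solutions which agree with $\hat\phi$ to any prescribed order. Hence $\hat\phi$ converges.

Take normal coordinates $(x,t)$ of the analytic hypersurface $\{x_n=\hat\phi\}$, Euclidean at the origin. Then $\Gamma=\{t=\delta(x)\}$ with $\delta$ flat at $0$. We must show that $\delta=0$ near $0$.

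Let $w_0$ be the analytic solution of $Lw_0=f$ with zero Cauchy data on $\{t=0\}$. Since $f\not\equiv0$, we have $\partial_tw_0=t^la(x,t)$ with $l\ge1$ and $a(\cdot,0)\not\equiv0$. So $a(x,\delta(x))$ has finite order at $0$, and (F3) applies to it after a rotation. The function $v=w-w_0$ is flat at $0$, by uniqueness for the formal Cauchy problem. Moreover,
\begin{equation}\label{flat}
|v(x,\delta)|\le C|\delta|^{l+1},\qquad\partial_tv(x,\delta)=-\delta^la(x,\delta),\qquad|Lv|\le C|\delta|^{2l}\ \mbox{ for }t\ge0 .
\end{equation}

We use the Carleman estimate of \cite{EV} in the form of \cite[Theorem 2.1]{NRT}. Let $L$ be elliptic, with real Lipschitz principal coefficients equal to those of $\Delta$ at $0$, and with bounded lower order coefficients. Then there is a weight $\varrho=\varphi(|(x,t)|)$, with $\varphi$ smooth, $\varphi(0)=0$ and $\varphi'>0$, such that
\begin{equation}\label{carl}
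\|\varrho^{-\tau}U\|_{L^2}\le C\|\varrho^{-\tau}LU\|_{L^2}
\end{equation}
for all large $\tau$ and all $U\in H^2$ supported in a fixed punctured ball. By odd reflection in $t$ and a cutoff at the origin, \eqref{carl} holds on $\{t>0\}$ for smooth $U$ of small support which vanish on $\{t=0\}$ and are flat at $0$.

Put $E=(\varrho/r)^\tau$ and consider the statement
\begin{equation}\label{ind}
|v|\le E\ \mbox{ on }\{\varrho<r,\ t\ge0\},\qquad|\delta|^l\le E\ \mbox{ on }\{\varrho<r,\ t=0\}.
\end{equation}
By flatness, it holds for any fixed large $\tau$ if $r$ is small. Assume \eqref{ind}. Write $A\preceq B$ if $A\le(\tau/\varrho)^CB$ for $\varrho<(1-C/\tau)r$, with $C$ independent of $\tau$ and $r$. On balls of radius $\varrho/\tau$ the function $E$ varies by a bounded factor, and we apply (F1) and (F3) on such balls. Let $\gamma=1+1/l$ and $\eps=1/(8l)$.

By (F1), $|\partial^\alpha v|\preceq E^{1-\eps}$. Taylor's formula of order $2l$ at $t=0$ gives the same bound for $\partial_tv$ when $|t|\le|\delta|$. Hence $|v(x,0)|\preceq E^{\gamma-\eps}$, by \eqref{flat}.

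Let $U=\chi\cdot(v-v(x,0))$, where the cutoff $\chi$ varies only in a layer $1-2C/\tau<\varrho/r<1-C/\tau$. In this layer $E\ge c$. So $|LU|\preceq E^{\gamma-2\eps}$, by \eqref{flat} and (F1). Now \eqref{carl} with exponent $(\gamma-2\eps)\tau-C$, followed by (F1), gives $|\partial^\alpha v|\preceq E^{\gamma-3\eps}$. Taylor's formula and \eqref{flat} give $|\delta^la(x,\delta)|\preceq E^{\gamma-3\eps}$. By (F3),
\[
|v|\preceq E^{1+\frac1{2l}},\qquad|\delta|^l\preceq E^{1+\frac1{2l}} .
\]
Thus \eqref{ind} holds with $\tau'=(1+\frac1{4l})\tau$ and $r'=r\,(r/\tau)^{C/\tau}$. Under iteration $\tau$ grows geometrically, so the radii have a positive limit. Therefore $\delta=0$ near $0$. \qed

\subsection{Proof of Theorem \ref{FB} in Case 2}
Let $g_m$ be the leading homogeneous Taylor term of $g_0$, of degree $m$. After a rotation, $\partial_1^mg_m\ne0$.

We first describe the plan. In the linearized problem, the product of $g_0$ and the displacement of $\Gamma$ is analytic, and a smooth quotient of analytic functions is analytic \cite{Ma}. This cannot simply be iterated, because each step reduces the radius of analyticity. Instead we introduce a number $M(r)$ such that $e^{-M(r)}$ measures the distance from $\phi$ to analytic solutions at scale $r$. It obeys three-ball inequalities, but only over ranges in which it changes by a factor less than $3/2$. Assuming that $M(r)$ is always finite, we prove that it grows faster than any power of $1/r$ (Lemma \ref{lem:lower}), and also that it grows at most like a power (Lemma \ref{lem:upper}).

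\subsubsection{Approximate analytic solutions}
For $z=x+iy\in\C^d$ let $\Lambda(z)=(|z|^2+2|x\wedge y|)^{1/2}$ be the Lie norm. It is a complex norm, and $\Lambda(z)^2=|x_\parallel|^2+(|x_\perp|+|y|)^2$, where the components are taken relative to $y$. For a small $\kappa>0$ define the real norms
\[
N_1(z)=|z|+2|y|,\qquad N_2(z)=\Lambda(z)+\kappa|y| .
\]
They are even in $y$ and equal $|x|$ on $\R^d$. Also $|z|\le N_1\le3|z|$ and $|z|\le N_2\le2|z|$.

For $y\ne0$ and $\xi\in\R^d$ put $\nu_y(\xi)=\big((1-\frac\kappa2)|\xi_\perp|+\frac2\kappa|\xi_\parallel|\big)/|y|$. Both norms satisfy
\begin{equation}\label{hull}
N\big(x+\xi+i(1-\nu_y(\xi))y\big)\le N(x+iy)\qquad\mbox{if }\nu_y(\xi)\le1 .
\end{equation}
Indeed, $|z|$ increases by at most $|\xi|\le2\nu_y|y|$, and $\Lambda$ by at most $|\xi_\parallel|+\frac\kappa2|\xi_\perp|\le\kappa\nu_y|y|$.

We work on the sets
\[
\Omega^j(p,s)=\{z\in\C^d:N_j(z-p)<s\}\subset\{|z|<r_0\},\qquad p\in\R^d,\quad j=1,2,
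\]
where $r_0$ is small. We write $\Omega_s$ when $j$ and $p$ are fixed. The constants $c$, $C$ and $r_0$ may depend on $\kappa$.

Fix a small $T>0$ and put $\lambda=1-t/T$. Note that $w(\cdot,T)$ is holomorphic near $0$. Given $\psi$, the substitution $x_n=t+\lambda\psi(z)$, $0\le t\le T$, turns a function $u$ into $u_\psi(z,t)=u(z,t+\lambda\psi)$. It turns $L$ into
\[
L_\psi=\sum_{j=1}^d(\partial_j-\lambda\,\partial_j\psi\,D_n)^2+D_n^2+b_\psi,\qquad D_n=(1-\psi/T)^{-1}\partial_t .
\]
Fix $T_1<T/2$ such that $b_\psi$ and $f_\psi$ are defined for complex $|\psi|\le T_1$. Put $C_0=\|\phi\|_{C^{m+2}}+2$.

\begin{definition}
An approximation of level $M\ge1$ on $\Omega$ is a pair of smooth functions $\psi$ on $\Omega$ and $W$ on $\Omega\times[0,T]$, holomorphic in $z$ and real for real $z$, such that
\begin{description}
\item[(A1)] $|\psi|\le T_1$, and $|\partial^\alpha\psi|\le C_0-1/M$ for $|\alpha|\le m+2$;
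\item[(A2)] $L_\psi W=f_\psi$, \ $W(z,0)=0$, \ $W(z,T)=w(z,T)$;
\item[(A3)] the function $H=D_nW(\cdot,0)$ satisfies $|H|\le e^{-M}$ on $\Omega$;
\item[(A4)] on the real points, $|\psi-\phi|\le e^{-0.9M}$ and $\|W-w_\psi\|_{L^2}\le e^{-1.7M}$.
\end{description}
We put $g(z)=f(z,\psi(z))$. The supremum of the levels of approximations on $\Omega$ is denoted by $M(\Omega)$.
\end{definition}

The set function $M(\Omega)$ does not involve $\kappa$, and it does not increase when $\Omega$ grows. If it is infinite for some $\Omega^j(0,s)$, then $\phi$ is analytic near $0$ by Montel's theorem. \emph{From now on we assume that all the numbers $M(\Omega^j(0,s))$ are finite}, and we derive a contradiction.

We call $M$ \emph{large for} $(s,h)$, where $0<h<s/2$, if
\[
M\ge C_*(s/h)^{C_*}\log(1/s).
\]
Here $C_*$ is a sufficiently large constant, which may increase from one lemma to the next. For such $M$, factors $h^{-C}$ are absorbed by any small fixed power of $e^M$. When a proof shrinks $\Omega_s$ a bounded number of times, each step uses a fixed fraction of $h$.

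Consider an approximation on $\Omega_s$ of level $M\ge C\log(1/s)$. By (A4), Cauchy's estimates and (F1), $|\partial^\alpha(\psi-\phi)(p)|\le e^{-M/2}$ for $|\alpha|\le m+1$. Together with (A1) this gives
\begin{equation}\label{basic}
|\psi|+|\nabla\psi|\le Cr_0,\qquad\|g\|_{C^{m+1}}\le C,\qquad|\partial_1^mg|\ge c\qquad\mbox{on }\Omega_s .
\end{equation}
If $p=0$, we also have
\begin{equation}\label{cone}
|\partial^\alpha(g-g_m)(z)|\le C|z|^{m+1-|\alpha|}+Ce^{-M/2},\qquad|\alpha|\le m+1 .
\end{equation}
We need one more standard fact.
\begin{description}
\item[(F4)] If $F$ is holomorphic on $\Omega_s$, $|F|\le1$, and $|F|\le\eta\le1$ on the real points, then $|F|\le\eta^{c(h/s)^C}$ on $\Omega_{s-h}$. Indeed, the two-constants theorem on half-discs gives $|F|\le\eta^c$ on $\Omega_{s/10}$. One then uses it again, with a Harnack chain, in the convex sections of $\Omega_s$ by complex lines through $p$.
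\end{description}

The next lemma gives analytic regularity with no loss in the domain. Its proof uses the parameter trick of \cite{An,KLM}.

\begin{lemma}\label{lem:lin}
Let $\psi$ be holomorphic on $\Omega_s$, with $|\psi|+|\nabla\psi|\le Cr_0$. Let $V$ be a smooth $L^2$ solution of $L_\psi V=S$ on $(\Omega_s\cap\R^d)\times[0,T]$. Suppose that $S$, $V(\cdot,0)$ and $V(\cdot,T)$ extend to smooth functions holomorphic in $z\in\Omega_s$. Then so does $V$, and
\[
\sup_{\Omega_{s-h}\times[0,T]}(|V|+|\partial_tV|)\le h^{-C}\Big(\|V\|_{L^2}+\sup_{\Omega_s\times[0,T]}\big(|S|+|V(\cdot,0)|+|V(\cdot,T)|\big)\Big).
\]
\end{lemma}
\begin{proof}
After subtracting a function affine in $t$, we may assume that $V=0$ for $t=0,T$. Each point of $\Omega_{s-2h}$ lies on a segment $[x^0,x^0+iy^0]$ with $x^0+iy^0\in\partial\Omega_{s-h}$ and $|y^0|\ge h/3$. Put
\[
\chi(x)=\min\Big\{1,\big(1+ch/|y^0|-\nu_{y^0}(x-x^0)\big)_+\Big\}.
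\]
Then $\chi=1$ on a ball about $x^0$ of radius comparable to $h$. Moreover $|y^0||\nabla\chi|\le C$ and $|y^0\wedge\nabla\chi|\le1-\kappa/2$. Let $a\in\C^d$ lie within $c'h$ of the segment $[0,iy^0]$, with $c'$ small. By \eqref{hull}, $x+\chi(x)a\in\Omega_{s-h/2}$ on the support of $\chi$.

For real $a$, the function $V_a(x,t)=V(x+\chi(x)a,t)$ solves the pulled-back equation on $\{|x-p|<s-h/4\}\times(0,T)$, and $V_a-V\in H^1_0$. We write this equation in divergence form. Its coefficients and right-hand side extend holomorphically to all the complex $a$ above. If $\psi=0$ and $a=i\alpha$ with $\alpha\in[0,y^0]$, the principal coefficients form the symmetric matrix of
\[
(1+i\alpha\cdot\nabla\chi)(|\xi|^2+\xi_n^2)-2i(\alpha\cdot\xi)(\nabla\chi\cdot\xi)-\frac{|\nabla\chi|^2(\alpha\cdot\xi)^2}{1+i\alpha\cdot\nabla\chi}.
\]
The real part of this form is at least
\[
\xi_n^2+\frac{1-|\alpha\wedge\nabla\chi|^2}{1+(\alpha\cdot\nabla\chi)^2}\,|\xi|^2\ge c(|\xi|^2+\xi_n^2).
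\]
For small $c'$ and $r_0$ the problem is therefore uniformly coercive; the term of order zero is absorbed by Poincar\'e's inequality. By the Lax--Milgram theorem and Caccioppoli's inequality, $V_a\in H^1$ extends holomorphically in $a$, and its norm is bounded by the right-hand side in the lemma.

The average of $V_{a-\xi}(x^0+\xi,\cdot)$ over real $|\xi|<c''h$ is a holomorphic function of $a$ with values in $H^1(0,T)$. It extends $V(x^0+a,\cdot)$. The extensions along different segments agree, because their domains can be taken to be products of convex sets in $x$ and in $y$, the latter containing $0$. Finally, Cauchy's estimates and the equation bound $\partial_t^2V$ in $L^2(0,T)$, and give smoothness in $t$.
\end{proof}

By this lemma and the equation, every derivative of an approximation is bounded by some $h^{-C}$ over $\Omega_{s-h}$.

The lemma also produces $W$ from $\psi$. Let $\psi$ be as in the lemma, real on the real points and bounded in $C^2$. The function $w_\psi-\lambda\,w(x,\psi(x))$ has the boundary values in (A2). It satisfies the equation up to $O(\|\psi-\phi\|_{C^2}^2)$, because $w$ vanishes to second order on $\Gamma$ and $Lw=f$ above $\Gamma$. We correct it by an $H^1_0$ function on the real cylinder and apply Lemma \ref{lem:lin}. This gives $W$ satisfying (A2) and, on the real points,
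\begin{equation}\label{constr}
\|W-w_\psi\|_{L^2}\le C\|\psi-\phi\|^2_{C^2}.
\end{equation}

In particular, let $\psi$ be the Taylor polynomial of $\phi$ of degree $K$, on $\Omega^j(0,3s)$ with $s$ small. Then $|H|\le s^{-C}$ on $\Omega_{2s}$. By \eqref{constr} and (F1), $|H|\le s^{K-C}$ on the real points of $\Omega_{2s}$. So (F4) gives $|H|\le s^{cK-C}$ on $\Omega_s$. Here $c$ and $C$ do not depend on $K$, and hence
\begin{equation}\label{start}
M(\Omega^j(0,s))/\log(1/s)\to\infty\qquad\mbox{as }s\to0 .
\end{equation}

\subsubsection{A Newton step}
An approximation can be improved exactly when $H$ is nearly divisible by $g$. To state this, put
\[
[H]_U=\inf\Big\{\sup_U|H-gQ|:\ Q\mbox{ holomorphic in }U\Big\}.
\]

\begin{lemma}\label{lem:newton}
Let $M$ be large for $(s,h)$, let $(\psi,W)$ be an approximation on $\Omega_s$ of level at least $M$, and let $M'\le1.5M$.
\begin{description}
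\item[(i)] If $M(\Omega_s)\ge M'$, then $[H]_{\Omega_{s-h}}\le e^{2-M'}$.
\item[(ii)] If $[H]_{\Omega_s}<e^{-M'}$, then $M(\Omega_{s-h})\ge M'-2$.
\end{description}
\end{lemma}
\begin{proof}
{\bf Step 1:} Linearization. Let $(\psi',W')$ be a second pair satisfying (A1), (A2) and (A4) for some level at least $M$. Put $\delta=\psi'-\psi$ and $\omega=1+\sum_j(\partial_j\psi)^2$. We claim that for $s'\le s$ and $h'>0$,
\begin{equation}\label{linz}
\sup_{\Omega_{s'-h'}}|H'-H-g\delta/\omega|\le h'^{-C}\Big(\sup_{\Omega_{s'}}|\delta|^2+e^{-1.7M}\Big).
\end{equation}
Call a term negligible if it is bounded by an expression like the right-hand side. Consider the good unknown, in the sense of \cite{Al},
\[
V=W'-W-\lambda\delta D_nW .
\]
The derivative of $\mathcal F(\psi,W)=L_\psi W-f_\psi$ in the direction $(\delta,\lambda\delta D_nW)$ is $\lambda\delta D_n\mathcal F=0$, since this variation only changes the coordinates. So $L_{\psi'}V$ is negligible. Next, $V(\cdot,T)=0$, and $V(\cdot,0)=-\delta H$ is negligible. By (A4) and (F1),
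\begin{equation}\label{realH}
|D_n(W-w_\psi)|\le h'^{-C}e^{-1.65M}\quad\mbox{on the real points}.
\end{equation}
Since $w_{\psi'}-w_\psi=\lambda\delta D_nw_\psi+O(\delta^2)$, the real $L^2$ norm of $V$ is negligible too.

By Lemma \ref{lem:lin}, $\partial_tV(\cdot,0)$ is negligible. Hence so is $H'-H-\delta D_n^2W(\cdot,0)$. The equation at $t=0$ reads $\omega D_n^2W=g+O(|H|+|\nabla H|)$. This proves \eqref{linz}.

{\bf Step 2:} Proof of (i). We may assume $M'-1\ge M$. Let $(\psi',W')$ have level at least $M'-1$, and put $\Delta(s')=\sup_{\Omega_{s'}}|\delta|$. By (F4), $\Delta(s-h/2)\le\exp(-c(h/s)^CM)$. By \eqref{linz} and (F3),
\[
\Delta(s'-h')\le h'^{-C}\big(e^{-M}+\Delta(s')^2\big).
\]
We iterate this $O(\log(s/h))$ times with $h'=ch^2/s$. Since $M$ is large, we obtain $\Delta(s-3h/4)\le h^{-C}e^{-M}$. Now \eqref{linz} gives $|H+g\delta/\omega|\le e^{1-M'}+e^{-1.6M}$ on $\Omega_{s-h}$.

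{\bf Step 3:} Proof of (ii). We may assume that the level $M_1$ of $(\psi,W)$ is at most $M'-2$. Choose $Q$ with $|H-gQ|\le e^{-M'}$. After averaging $Q(z)$ with $\overline{Q(\bar z)}$, it is real on the real points. Put $\psi'=\psi-\omega Q$. By (F3), $|Q|\le h^{-C}e^{-M}$ on a smaller set. So $\psi'$ satisfies (A1) at level $M'-1$, because $1/M_1-1/(M'-1)\ge cM^{-2}$.

We have $\partial_n^2w=g_0/(1+|\nabla\phi|^2)$ on $\Gamma$. Hence \eqref{realH}, (A4) and (F1) give
\[
\omega H=g(\psi-\phi)+O(e^{-1.6M})\quad\mbox{on the real points}.
\]
Thus $|g(\psi'-\phi)|\le Ce^{-M'}$ there. By (F3) and (F1), $\|\psi'-\phi\|_{C^2}\le e^{-0.9M'}$ on the real points of a smaller set. Now \eqref{constr} provides $W'$ satisfying (A2) and (A4). Finally, \eqref{linz} gives $|H'|\le|H-gQ|+e^{-1.6M}\le e^{1-M'}$.
\end{proof}

Near divisibility is a local property.

\begin{lemma}\label{lem:glue}
Assume \eqref{basic}. If $[H]_{B(z,h/3)}<\eta$ for all $z\in\Omega_{s-h}$, then
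\[
[H]_{\Omega_{s-2h}}\le C(s/h)^C\big(1+s^{-m}\sup\nolimits_{\Omega_s}|g|\big)\,\eta .
\]
\end{lemma}
\begin{proof}
Let $\chi_i$ be a partition of unity on $\Omega_{s-h}$, subordinate to balls $B(z_i,h/6)$ of bounded overlap, with $|\nabla\chi_i|\le C/h$. Choose $Q_i$ with $|H-gQ_i|\le\eta$ on $B(z_i,h/3)$. By (F3), $|Q_i-Q_j|\le Ch^{-m}\eta$ where the supports meet. Hence $|\bar\partial\sum\chi_iQ_i|\le Ch^{-m-1}\eta$.

On the convex set $\Omega_{s-h}$, H\"ormander's theorem \cite{Ho} gives $v$ with $\bar\partial v=\bar\partial\sum\chi_iQ_i$ and $\|v\|_{L^2}\le Cs\|\bar\partial v\|_{L^2}$. Put $Q=\sum\chi_iQ_i-v$, and apply the mean value inequality to the holomorphic function $H-gQ=\sum\chi_i(H-gQ_i)+gv$.
\end{proof}

To estimate $[H]$ on small balls we use
\[
R(z,Z)=H(z)-\frac{g(z)}{2\pi}\int_0^{2\pi}\frac Hg\,(z+e^{i\theta}Z)\,d\theta .
\]
This function is holomorphic in $(z,Z)$ as long as the disc $\{z+\zeta Z:|\zeta|\le1\}$ lies in the domain and $g\ne0$ on its boundary circle. It does not change if a holomorphic multiple of $g$ is added to $H$. Therefore, for any ball $B$ on which $R(\cdot,Z)$ is defined and any open set $U$ containing the disc,
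\begin{equation}\label{res}
[H]_B\le\sup_B|R(\cdot,Z)|,\qquad
|R(z,Z)|\le\Big(1+\frac{|g(z)|}{\min_\theta|g(z+e^{i\theta}Z)|}\Big)[H]_U .
\end{equation}

\subsubsection{A lower bound}
\begin{lemma}\label{lem:lower}
We have $\log M(\Omega^1(0,r))/\log(1/r)\to\infty$ as $r\to0$.
\end{lemma}
\begin{proof}
Put $\mathsf M(\sigma)=M(\Omega^2(0,e^{-\sigma}))$.

{\bf Step 1:} A three-ball inequality. Let $\sigma_1$ be large and $\sigma_1+8\kappa\le\sigma_2\le\sigma_3$. Suppose that $C\sigma_3\le\mu_1\le\mathsf M(\sigma_1)$ and $\mu_1\le\mu_3\le\min(\mathsf M(\sigma_3),1.4\mu_1)$. We claim that
\begin{equation}\label{three}
\mathsf M(\sigma_2)\ge\mu_2-C,\qquad\mu_2:=\mu_1+(\mu_3-\mu_1)\frac{\sigma_2-\sigma_1-8\kappa}{\sigma_3-\sigma_1}.
\end{equation}
Put $s_j=e^{-\sigma_j}$, and take an approximation of level at least $\mu_1-1$ on $\Omega_{s_1}$. By Lemma \ref{lem:newton}(i), $[H]\le e^{2-\mu_3}$ on $\Omega_{(1-\kappa)s_3}$.

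Let $z\in\Omega_{(1+2\kappa)s_2}$. By (F2) there is $Z$ with $|Z|\le\kappa s_2$ such that $|g_m(z'+e^{i\theta}Z)|\ge cs_2^m$ for all $z'\in B(z,cs_2)$. Consider $R(\zeta z',\zeta Z)$ on the annulus
\[
e^{-8\kappa}s_3/s_2\le|\zeta|\le e^{-8\kappa}s_1/s_2 .
\]
Since $N_2(\zeta\,\cdot)\le(1+\kappa)|\zeta|N_2$, the corresponding discs lie in $\{N_2<e^{6\kappa}|\zeta|s_2\}$. By \eqref{cone} and the homogeneity of $g_m$, the factor in \eqref{res} is bounded on the whole annulus. So $|R|\le Ce^{-\mu_1}$ on the outer circle and $|R|\le Ce^{-\mu_3}$ on the inner circle. Hadamard's three-circle theorem gives $|R(z',Z)|\le Ce^{-\mu_2}$. Lemma \ref{lem:glue} with $h=cs_2$ gives $[H]\le Ce^{-\mu_2}$ on $\Omega_{(1+\kappa)s_2}$. Lemma \ref{lem:newton}(ii) now proves \eqref{three}.

{\bf Step 2:} Let $t_j=A\kappa(1.1)^j$ for $j\ge0$, where $A$ is a large absolute constant. Let $\varphi(t)=2t-\sqrt{t_0t}$. Then $\varphi(t_{j+1})\le1.32\,\varphi(t_{j-1})$. At $t_j$, the chord of $\varphi$ over $[t_{j-1},t_{j+1}]$ exceeds $\varphi$ by at least $c_1t_0$, where $c_1>0$ is absolute.

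Let $\sigma$ be large. By \eqref{start}, the minimum $a=\min_j\mathsf M(\sigma+t_j)/\varphi(t_j)$ is attained, and $a\to\infty$ as $\sigma\to\infty$. Suppose it is attained at some $j\ge1$. Apply \eqref{three} at the points $\sigma+t_{j-1}$, $\sigma+t_j$, $\sigma+t_{j+1}$, with $\mu_1=a\varphi(t_{j-1})$ and $\mu_3=a\varphi(t_{j+1})$. This is allowed by \eqref{start}, since $\mu_1\ge\mathsf M(\sigma+t_j)/1.32$. We obtain the contradiction
\[
\mathsf M(\sigma+t_j)\ge a\big(\varphi(t_j)+c_1A\kappa-16\kappa\big)-C>a\varphi(t_j).
\]
So the minimum is attained at $j=0$. Choosing $t_j\in(1/1.1,1]$, we find
\[
\mathsf M(\sigma+1)\ge\mathsf M(\sigma)/(1.1A\kappa)\qquad\mbox{for all large }\sigma .
\]
Since $\Omega^1(0,r)\subset\Omega^2(0,2r)$, the lower limit of the quotient in the lemma is at least $-\log(1.1A\kappa)$. This quotient does not depend on $\kappa$, and $\kappa$ may be taken arbitrarily small.
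\end{proof}

\subsubsection{Exclusion of exponential profiles}
From now on $\kappa=10^{-5}$. The next lemma says that $\log M(\Omega_s)$ cannot be touched from below by a steep line, provided the zeros of $g$ can be followed across $\partial\Omega_s$.

\begin{lemma}\label{lem:prof}
Let $\Omega_s=\{N(z-p)<s\}$, $0<\ell<s/10$ and $\mu=M(\Omega_s)<\infty$. Let $g^*$ belong to an approximation on $\Omega_{s+4\ell}$ whose level is large for $(s,\kappa\ell)$. Suppose that every $z$ with $s-\ell\le N(z-p)\le s+2\kappa\ell$ has one of the following properties.
\begin{description}
\item[(a)] There are $X,Z\in\C^d$ with $|Z|\le\kappa\ell$ such that, for all $|\zeta|\le1$ and all $\theta$,
\[
N(z-p+\zeta X)\le N(z-p)+(\re\zeta+10\kappa)\ell,\qquad|g^*(z+\zeta X+e^{i\theta}Z)|\ge\ell^{m+1}.
\]
\item[(b)] There is a set $\Omega^1(p',s')\subset\Omega_{s+\ell/8}$ with $M(\Omega^1(p',s'))\ge2\mu$ and $z\in\Omega^1(p',s'-\ell/10)$.
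\end{description}
Then the inequality $M(\Omega_{s+t\ell})\ge(1-\kappa)\mu e^{-t}$ fails for some $t\in[-1,1]$.
\end{lemma}
\begin{proof}
Suppose that the inequality holds for all these $t$. Take an approximation on $\Omega_{s+\ell/8}$ of level at least $0.87\mu$. Lemma \ref{lem:newton} applies to it with any $M'\le1.3\mu$. Part (i) gives
\begin{equation}\label{prof}
\log[H]_{\Omega_{s+t\ell}}\le2-(1-2\kappa)\mu e^{-t},\qquad|t|\le1/9 .
\end{equation}
By (A4) and (F4), $|g-g^*|\le\ell^{m+2}$ on $\Omega_{s+\ell/9}$.

We claim that $[H]_{B(z,\ell^{m+2})}<e^{-1.002\mu}$ for every $z\in\Omega_{s+2\kappa\ell}$. For $z\in\Omega_{s-\ell}$ this follows from \eqref{prof}. In case (b) it follows from Lemma \ref{lem:newton}(i) on $\Omega^1(p',s')$.

In case (a), let $z'\in B(z,\ell^{m+2})$. Then $R(z'+\zeta X,Z)$ is holomorphic for $|\zeta|\le1/10$. The corresponding disc lies in $\Omega_{s+t\ell}$ with $t=\re\zeta+16\kappa$. The mean of $e^{-\re\zeta}$ over $|\zeta|=1/10$ is at least $1+1/400$. Since $\log|R|$ is subharmonic, \eqref{res} and \eqref{prof} give
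\[
\log|R(z',Z)|\le C\log(1/\ell)-(1-18\kappa)(1+\tfrac1{400})\mu<-1.002\mu .
\]
This proves the claim.

Lemma \ref{lem:glue} loses only a factor $\ell^{-C}$, so $[H]_{\Omega_{s+\kappa\ell}}<e^{-1.001\mu}$. By Lemma \ref{lem:newton}(ii), $M(\Omega_s)\ge1.001\mu-2>\mu$, a contradiction.
\end{proof}

To verify (a) we argue as in Yomdin's quantitative Sard theorem \cite{Yo}. We use the following standard facts on semialgebraic sets of bounded complexity \cite{vdD}. Their projections have bounded complexity and admit semialgebraic sections of bounded complexity. Such a subset of $\R$ is a union of boundedly many intervals and points. The domain of such a function of one variable splits into boundedly many points and intervals, on each of which the function is $C^1$, monotone and of constant sign. Treating each real component separately, we see that a semialgebraic curve $\gamma$ of bounded complexity satisfies
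\begin{equation}\label{var}
\int|\gamma'|\le C\sup|\gamma|,\qquad\int\frac{|\gamma'|}{|\gamma|}\le C\Big(1+\log\frac{\sup|\gamma|}{\inf|\gamma|}\Big).
\end{equation}

\begin{lemma}\label{lem:rad}
There is $j_0=j_0(m,d)$ such that the following holds for all sufficiently large $\Theta$. For every polynomial $P\ne0$ of degree at most $m$ there is $j\in\{1,\dots,j_0\}$ such that, whenever $\Theta^{8j}\le|\eta|\le\Theta^{8j+7}$ and $\Theta^{-2}\le l\le\Theta^4$, some $Y\in\C^d$ satisfies
\[
\big|Y-\eta/|\eta|\big|\le\kappa,\qquad|\partial_YJ_lP(\eta)|\le\Theta^{-5}|J_lP(\eta)| .
\]
\end{lemma}
\begin{proof}
Call $\rho$ bad if no such $Y$ exists for some $\eta$ with $|\eta|=\rho$ and some $l\in[\Theta^{-2},\Theta^4]$. The number of components of the bad set is bounded independently of $P$ and $\Theta$. Let $j_0$ exceed this bound. If the assertion fails, one component meets two of the ranges. Then some interval $[\Theta^{8j+7},\Theta^{8j+8}]$ with $1\le j<j_0$ is entirely bad.

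On this interval choose bad pairs $(\eta(\rho),l(\rho))$ semialgebraically, and put $J(\rho)=J_{l(\rho)}P(\eta(\rho))$. Testing $Y=\eta'(\rho)$, we find that for almost every $\rho$
\[
\mbox{either}\quad\rho\,|(\eta/\rho)'|>\kappa\qquad\mbox{or}\qquad|J'|/|J|+m|l'|/l>\Theta^{-5}.
\]
Here $\sup|J|/\inf|J|\le\Theta^C$. By \eqref{var}, the first alternative holds on a set of logarithmic measure at most $C$, and the second on a set of length at most $C\Theta^5\log\Theta$. For large $\Theta$ these two sets cannot cover the interval.
\end{proof}

\subsubsection{An upper bound}
The following lemma contradicts Lemma \ref{lem:lower}, and so it completes the proof of Theorem \ref{FB}.

\begin{lemma}\label{lem:upper}
We have $\log M(\Omega^1(0,r))\le C\log(1/r)$ for small $r$.
\end{lemma}
\begin{proof}
Put $F(s)=\log M(\Omega^1(0,rs))$. We shall find, for every small $r$, a number $s_*\in[1,2]$ with
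\begin{equation}\label{goal}
F(1/4)-F(s_*)\le\tfrac14\big(F(s_*)-F(4)\big)+C,
\end{equation}
where $C$ does not depend on $r$. This suffices. Indeed, let $r_j=s_*r$ for $r=4^{-j}$. By monotonicity, the increments $d_j=\log M(\Omega^1(0,r_j))-\log M(\Omega^1(0,r_{j-1}))$ satisfy $d_{j+1}\le d_j/4+C$. Hence they are bounded.

In the rest of the proof, lengths are measured in units of $r$. We write $\Omega_s=\Omega^1(0,s)$, and replace $g$ by $G(z)=r^{-m}g(rz)$. The lower bound in (a) then reads $|G|\ge r\ell^{m+1}$. Fix $C_1$ such that a level $h^{-C_1}\log(1/r)$ is large for all pairs of lengths between $h^2$ and $4$.

We choose $\eps$, then $h_0$, then $r$ sufficiently small. Below, $h\le100h_0$ is a power of $2$, and
\[
\Theta=h^{-\eps},\qquad\eps'=\eps/(16d).
\]

{\bf Step 1:} Choice of $s_*$. Let $s_h$ be the supremum of those $s\le4$ for which $M(\Omega_s)>h^{-C_1}\log(1/r)$. If $s_h\le1/8$, put $E_h=\emptyset$. Otherwise fix an approximation on $\Omega_{s_h-h}$ of level greater than $h^{-C_1}\log(1/r)$, and let $G$ belong to it. By \eqref{cone}, $G=g_m+O(r)$ in $C^{m+1}$. In particular $|J_hG|\ge ch^m$.

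Call a point $z$ \emph{good} if there is $X\in\C^d$, real if $z$ is real, such that
\begin{equation}\label{good}
\partial_XN_1(z)=1,\qquad|X|\le\Theta,\qquad|\partial_XJ_hG(z)|\le\Theta\,|J_hG(z)| .
\end{equation}
Here $\partial_X$ is the real directional derivative. Let $E_h$ be the set of $s\in[1/8,s_h-h^{\eps'}]$ for which $\partial\Omega_s$ contains a point that is not good. Taking $X=z/N_1(z)$ and using Euler's identity, we see that
\begin{equation}\label{empty}
E_h=\emptyset\qquad\mbox{if }h^{m+1}\ge r .
\end{equation}

In general, cover the closure of $\Omega_{s_h-h^{\eps'}}$ by at most $C\Theta^{1/4}$ cubes of side $h^{2\eps'}$. By Cauchy's estimates, on each cube $G$ differs by at most $h^{m+1}$ in $C^{m+1}$ from a polynomial $\tilde G$ of degree bounded in terms of $\eps$, $m$ and $d$. At a point which is not good, \eqref{good} with $\tilde G$ and $\Theta/2$ in place of $G$ and $\Theta$ has no solution $X$.

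The points of the cube with the latter property form a semialgebraic set of bounded complexity. Over its image under $N_1$ choose a semialgebraic section $\gamma(s)$. Split it into $C^1$ pieces, each of which is either real or nowhere real. The vector $X=\gamma'$ satisfies $\partial_XN_1=1$. Therefore
\[
|\gamma'|+\frac{|(J_h\tilde G\circ\gamma)'|}{|J_h\tilde G\circ\gamma|}>\frac\Theta2 .
\]
By \eqref{var}, the image consists of boundedly many intervals of total length at most $C\Theta^{-1}\log(1/h)$. Summing over the cubes, the $h^\eps$-neighborhood of $E_h$ has measure at most $h^{\eps/2}$. In view of \eqref{empty}, for small $r$ we can choose $s_*\in[1,2]$ with
\begin{equation}\label{sstar}
\operatorname{dist}(s_*,E_h)\ge h^\eps\qquad\mbox{for all }h .
\end{equation}

{\bf Step 2:} A touching point. For $0<a\le5/4$ put
\[
\ell_a(s)=h_0\big(a+(s-s_*)_++4(s_*-s)_+\big)^2,\qquad\Psi_a(s)=\int_s^\infty\frac{dt}{\ell_a(t)} .
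\]
The function $\sqrt{\ell_a}$ is $1$-Lipschitz, and
\[
\Psi_a(s_*)=\frac1{h_0a},\qquad\ell_a^{-1/2}\le\Psi_a\le\frac5{4h_0a},\qquad\Psi_a\le\frac1{h_0}\ \mbox{ on }[3,4].
\]
Let $A=F(1/4)-F(4)$. If $A\le1/h_0$, then \eqref{goal} is clear. Otherwise put $a_0=5/(4h_0A)$ and consider
\[
I_a=F-F(4)-\Psi_a+1/h_0\quad\mbox{on }[1/8,4],\qquad a_0\le a\le5/4 .
\]
We have $I_a\ge0$ outside $(1/4,3)$, and $I_{5/4}\ge0$ everywhere. If $\inf I_{a_0}\ge-1$, then $F(s_*)-F(4)\ge\frac45A-1/h_0-1$, which gives \eqref{goal}.

It remains to exclude the other case. By continuity in $a$, we then have $\inf I_a=-1$ for some $a$. Choose $s\in(1/4,3)$ with $I_a(s)\le-1+\kappa/2$. Put $\mu=M(\Omega_s)$ and $\ell=\ell_a(s)$, and fix $h$ by $h\le\ell<2h$. Then
\begin{equation}\label{touch}
F(s+t\ell)\ge\log\mu-t-Ch^{1/4}|t|-\kappa/2\qquad\mbox{for }|t|\le h^{-1/4}.
\end{equation}
Moreover, $F(s+2h^{\eps'})\ge F(4)+ch^{-\eps'}-1/h_0-1$. By \eqref{start}, this gives $s_h\ge s+2h^{\eps'}$ for small $r$, uniformly in $h$. So the approximation fixed in Step 1 can be used for $g^*$ in both applications of Lemma \ref{lem:prof} below. Since $|s-s_*|\le(\ell/h_0)^{1/2}$, it follows from \eqref{empty} and \eqref{sstar} that every $z$ with $|N_1(z)-s|\le\ell$ is good.

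Let $z$ be such a point, with $X$ as in \eqref{good}. There is a polynomial $P$ of degree at most $m$, constant in the direction $\C X$, such that $|J_1P(0)|\ge1/2$ and
\begin{equation}\label{model}
\Big|\frac{G(z+h\eta)}{|J_hG(z)|}-P(\eta)\Big|\le h^{1/2}\qquad\mbox{for }|\eta|\le h^{-1/(4m+4)} .
\end{equation}
Indeed, the Taylor polynomial of degree $m$ of the quotient has error $O(h|\eta|^{m+1})$. By \eqref{good}, its derivative along $X$ has coefficients $O(h\Theta)$, and $|X|\ge1/3$. We obtain $P$ by composing it with the orthogonal projection along $\C X$.

We now show that each $z=x+iy$ with $s-\ell\le N_1(z)\le s+2\kappa\ell$ has property (a) or (b). By \eqref{touch}, this will contradict Lemma \ref{lem:prof}.

{\bf Step 3:} Points with $|y|\ge\Theta^3h$ satisfy (a). We have $\partial_{\zeta X}N_1(z)=\re(\beta\zeta)$ for some $\beta\in\C$ with $\re\beta=1$. Use the vector $\ell X/\beta$ in (a). The Hessian of $N_1$ is $O(1/|y|)$, so the error in the linear approximation of $N_1$ is $O(\ell/\Theta)$. This gives the first inequality. By (F2) and \eqref{model} there is $Z$ with $|Z|\le\kappa h$ and $|G(z+\zeta\ell X/\beta+e^{i\theta}Z)|\ge ch^m$ for $|\zeta|\le1$. This gives the second.

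{\bf Step 4:} For every real $x^0$ with $|x^0|=s$,
\begin{equation}\label{corner}
M(\Omega^1(x^0,\Theta^8h))\ge2\mu .
\end{equation}
At $x^0$ the set $\Omega_s$ has a corner, so Step 3 does not apply. We use the norm $N_2$ about a nearby center instead. Take $X\in\R^d$ and $P$ for the point $x^0$, and take $j$ from Lemma \ref{lem:rad}. Put
\[
\tau=\Theta^{8j+1},\qquad p=x^0-5\tau hX .
\]
Every power of $\Theta$ in this step has an exponent bounded in terms of $m$ and $d$. We take $\eps$ so small that these powers are all much smaller than $h^{-1/(4m+4)}$.

Since $\partial_XN_1(x^0)=1$, we have $|p|\le s-4\tau h$. Hence $\Omega^2(p,\rho h)\subset\Omega_{s+(3\rho-4\tau)h}$. On the interval $\tau/2\le\rho\le2\Theta^5\tau$ we compare
\[
\Phi(\rho)=\log M(\Omega^2(p,\rho h))-\log\mu\qquad\mbox{with}\qquad\Phi_0(\rho)=\frac\tau\Theta-\frac{\rho^2}{\Theta^4\tau}.
\]
By \eqref{touch}, $\Phi\ge\tau/3$ for $\rho\le\tau$, and $\Phi\ge-4\rho$ throughout. So $\Phi>\Phi_0$ outside $(\tau,\Theta^5\tau)$.

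Suppose that $\inf(\Phi-\Phi_0)<0$. Choose $\rho\in(\tau,\Theta^5\tau)$ at which the infimum is attained up to $\kappa/2$. Put $l=\Theta^4\tau/(2\rho)\in[\Theta^{-2},\Theta^4]$. Then
\begin{equation}\label{touch2}
\Phi(\rho+tl)\ge\Phi(\rho)-t-\kappa\qquad\mbox{for }|t|\le1 .
\end{equation}
We check (a) for the set $\Omega^2(p,\rho h)$, with $lh$ in place of $\ell$. Consider a point $p+h\eta$ with $|N_2(\eta)-\rho|\le l$. Take $Y$ from Lemma \ref{lem:rad} and put $Y'=Y|\eta|/N_2(\eta)$. Then $|Y'-\eta/N_2(\eta)|\le\kappa$. Because $\Lambda$ is a complex norm, for $|\zeta|\le1$ we obtain
\[
N_2(\eta+\zeta lY')\le N_2\Big(\Big(1+\frac{\zeta l}{N_2(\eta)}\Big)\eta\Big)+2\kappa l\le N_2(\eta)+(\re\zeta+5\kappa)l .
\]
On $B(\eta,3l)$ we have $l|\partial_{Y'}P|\le C\Theta^{-1}|J_lP(\eta)|$. So (F2) gives $Z$ with $|Z|\le\kappa l$ and
\[
|P(\eta+\zeta lY'+e^{i\theta}Z)|\ge c|J_lP(\eta)|\ge\Theta^{-C}.
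\]
Since $P$ is constant along $X$, moving the center from $x^0$ to $p$ does not change it. By \eqref{model}, $|G|\ge h^m\Theta^{-C}\ge r(lh)^{m+1}$ at the corresponding points. Thus (a) holds with the vectors $lhY'$ and $hZ$, and \eqref{touch2} contradicts Lemma \ref{lem:prof}.

Hence $\Phi\ge\Phi_0$, and in particular $\Phi(6\Theta\tau)\ge1$. As $\Omega^1(x^0,\Theta^8h)\subset\Omega^2(p,6\Theta\tau h)$, this proves \eqref{corner}.

{\bf Step 5:} Points with $|y|<\Theta^3h$ satisfy (b). Put
\[
x^0=s\,\frac x{|x|},\qquad p'=(s-\Theta^7h)\frac x{|x|},\qquad s'=\Theta^7h+\frac\ell8 .
\]
The set $\Omega^1(p',s')$ lies in both $\Omega_{s+\ell/8}$ and $\Omega^1(x^0,\Theta^8h)$. By \eqref{corner}, $M(\Omega^1(p',s'))\ge2\mu$. Finally,
\[
N_1(z-p')\le N_1(z)-|p'|+\frac{|y|^2}{\Theta^7h}\le\Theta^7h+3\kappa\ell<s'-\frac\ell{10}.
\]
This proves (b). The touching point of Step 2 therefore does not exist, and \eqref{goal} follows.
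\end{proof}

\section{Concluding remarks}
Theorem \ref{TH} proves the conjecture of \cite{LHY1} within the class of piecewise smooth interfaces, and extends it to all dimensions and to analytic indices. Analytic interfaces must be excluded, since balls of constant index have non-scattering energies \cite{CV2}.

We make no claim about interfaces which are not piecewise $C^\infty$. In Theorem \ref{FB}, the assumption $\phi\in C^\infty$ cannot be replaced by any finite degree of smoothness. Indeed, for odd $l\ge3$ the polynomial $w=(x_n^2-x_1^{2l})^2$ has zero Cauchy data on the hypersurface $x_n=|x_1|^l$, which is $C^{l-1}$ but not $C^l$. This does not conflict with Lemma \ref{lem:edge}, which uses the special form of $f$ in \eqref{loc}.

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989), 173--230.
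\bibitem{An} S. Angenent, Nonlinear analytic semiflows, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.
\bibitem{Ar} M. Artin, On the solutions of analytic equations, Invent. Math. 5 (1968), 277--291.
\bibitem{BPS} E. Bl{\aa}sten, L. P\"aiv\"arinta and J. Sylvester, Corners always scatter, Comm. Math. Phys. 331 (2014), 725--753.
\bibitem{CV} F. Cakoni and M. S. Vogelius, Singularities almost always scatter: regularity results for non-scattering inhomogeneities, Comm. Pure Appl. Math. 76 (2023); arXiv:2104.05058.
\bibitem{CV2} F. Cakoni and M. S. Vogelius, Transmission eigenvalues and non-scattering, arXiv:2602.06250.
\bibitem{CK} D. Colton and R. Kress, Inverse Acoustic and Electromagnetic Scattering Theory, 3rd ed., Springer, 2013.
\bibitem{vdD} L. van den Dries, Tame Topology and O-minimal Structures, Cambridge University Press, 1998.
\bibitem{EH} J. Elschner and G. Hu, Acoustic scattering from corners, edges and circular cones, Arch. Ration. Mech. Anal. 228 (2018), 653--690.
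\bibitem{EV} L. Escauriaza and S. Vessella, Optimal three cylinder inequalities for solutions to parabolic equations with Lipschitz leading coefficients, Contemp. Math. 333 (2003), 79--87.
\bibitem{Ho} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, Acta Math. 113 (1965), 89--152.
\bibitem{KN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977), 373--391.
\bibitem{KLM} H. Koch, G. Leoni and M. Morini, On optimal regularity of free boundary problems and a conjecture of De Giorgi, Comm. Pure Appl. Math. 58 (2005), 1051--1076.
\bibitem{LHY1} L. Li, G. Hu and J. Yang, Weakly singular corners always scatter, arXiv:1801.04037.
\bibitem{LHY2} L. Li, G. Hu and J. Yang, Piecewise-analytic interfaces with weakly singular points of arbitrary order always scatter, arXiv:2010.00748.
\bibitem{Ma} B. Malgrange, Ideals of Differentiable Functions, Oxford University Press, 1966.
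\bibitem{NRT} I. Naki\'c, C. Rose and M. Tautenhahn, A quantitative Carleman estimate for second order elliptic operators, arXiv:1502.07575.
\bibitem{PSV} L. P\"aiv\"arinta, M. Salo and E. V. Vesalainen, Strictly convex corners scatter, Rev. Mat. Iberoam. 33 (2017), 1369--1396.
\bibitem{SS1} M. Salo and H. Shahgholian, Free boundary methods and non-scattering phenomena, Res. Math. Sci. 8 (2021), Paper No. 58.
\bibitem{SS2} M. Salo and H. Shahgholian, A free boundary approach to non-scattering obstacles with vanishing contrast, arXiv:2506.22328.
\bibitem{Yo} Y. Yomdin, The geometry of critical and near-critical values of differentiable mappings, Math. Ann. 264 (1983), 495--515.
\end{thebibliography}
\end{document}
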